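\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\TV}[1]{\lVert #1\rVert_{\mathrm{TV}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\erf}{erf}
\allowdisplaybreaks

\begin{document}
\title[The $S_k$ shuffle for all block sizes]{Cutoff and Limit Profiles for the $S_k$ Shuffle for All Block Sizes}
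\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the $S_k$ shuffle of Nestoridi, Priestley and Schmid, every block of $k$ consecutive cards in a deck of $N$ is put in uniformly random order at rate one. We determine its total-variation distance from equilibrium up to an error which vanishes as $N\to\infty$, uniformly in time and in $2\le k\le N-1$. Cutoff occurs if and only if $k^3=o(N^2\log N)$, and the limit profile is then Gaussian. This includes the adjacent transposition shuffle. For the $S_k$ shuffle with boundaries, where cutoff was known for $k=o(N^{1/6})$, we prove cutoff for all $2\le k\le N-1$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Model and results}
The adjacent transposition shuffle is the basic example of a card shuffle that mixes by diffusion. Wilson \cite{Wilson} found the order of its mixing time together with a sharp lower bound, and Lacoin \cite{Lacoin} proved the matching upper bound. To understand what happens when the moves become less local, Nestoridi, Priestley and Schmid \cite{NPS} introduced the \textbf{$S_k$ shuffle}. Here each of the $N-k+1$ intervals of $k$ consecutive positions carries a rate one Poisson clock, and at a ring the cards in that interval are put in uniformly random order. They also introduced the \textbf{$S_k$ shuffle with boundaries}, in which shorter blocks at both ends of the deck are shuffled as well; see Section~\ref{sec:prelim}. We write $d(t)$ and $\tmix(\varepsilon)$ for the total-variation distance from equilibrium and the mixing time of the first chain, and $d'(t)$ and $\tmix'(\varepsilon)$ for those of the second. Set
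\[
\lambda_{N,k}:=\frac{\pi^2k(k^2-1)}{12N^2},\qquad
t_N:=\frac{\log N}{2\lambda_{N,k}}=\frac{6N^2\log N}{\pi^2k(k^2-1)} .
\]

Recall that \textbf{cutoff} means $\tmix(\varepsilon)/\tmix(1-\varepsilon)\to1$ for all $\varepsilon\in(0,1)$. The main theorem of \cite{NPS} states that the shuffle with boundaries has cutoff at $t_N$ when $k=o(N^{1/6})$. For the shuffle without boundaries, it is shown there that the mixing time has order $t_N$ when $k=o(N^{2/3})$, and that cutoff fails when $k=N^\delta$ with $\delta\in(2/3,1)$. Conjecture~7.3 of \cite{NPS} predicts cutoff at $t_N$ for both chains when $k=o(N^{1/2})$.\footnote{Numbered references to \cite{NPS} are to the arXiv version, in which the display of the conjecture omits the factor $\log N$.}

Our first result describes the $S_k$ shuffle for every block size and at every time. For a standard normal variable $\mathcal N$, let
\[
\Theta(p,a):=\E\Big[\big(1-p\,e^{a\mathcal N-a^2/2}\big)_+\Big],\qquad p\in[0,1],\ a\ge0 .
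\]
Then $\Theta(1,a)=\erf(a/\sqrt8)$ and $\Theta(p,0)=1-p$. With $\Theta(p,\infty):=1$, the function $\Theta$ is continuous on $[0,1]\times[0,\infty]$.

\begin{theorem}\label{thm:main}
For the $S_k$ shuffle,
\[
\lim_{N\to\infty}\ \max_{2\le k\le N-1}\ \sup_{t\ge0}\ \Big|d(t)-\Theta\big((1-e^{-t})^2,\sqrt N e^{-\lambda_{N,k}t}\big)\Big|=0 .
\]
\end{theorem}

The first argument of $\Theta$ is the probability that both end blocks have been shuffled. The second is the size of the slowest Fourier mode, measured against its equilibrium fluctuations. The following consequences are immediate.

\begin{corollary}\label{cor:main}
Let $2\le k=k(N)\le N-1$. If $k^3=o(N^2\log N)$, that is, if $t_N\to\infty$, then
\[
\lim_{N\to\infty}d\big(t_N+s/\lambda_{N,k}\big)=\erf\big(e^{-s}/\sqrt8\big)\qquad\text{for all }s\in\R .
\]
If $t_N\to t_*\in[0,\infty)$, then $\tmix(\varepsilon)\to\max\{t_*,-\log(1-\sqrt{1-\varepsilon})\}$ for all $\varepsilon\in(0,1)$. In particular, the $S_k$ shuffle has cutoff if and only if $k^3=o(N^2\log N)$.
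\end{corollary}

The boundary moves remove the obstruction to cutoff altogether.

\begin{theorem}\label{thm:boundary}
The $S_k$ shuffle with boundaries has cutoff for every sequence $2\le k=k(N)\le N-1$. More precisely, let $\varepsilon\in(0,1)$ and $s\in\R$.
\begin{enumerate}
\item[(i)] If $k=o(N)$, then $\tmix'(\varepsilon)=(1+o(1))\,t_N$.
\item[(ii)] If $k=o(N/\log N)$, then $d'(t_N+s/\lambda_{N,k})\to\erf(e^{-s}/\sqrt8)$.
\item[(iii)] If $\liminf k/N>0$, then $\tmix'(\varepsilon)=(1+o(1))\log N/(2N\gamma_{N,k})$. Here $\gamma_{N,k}$ is the Lyapunov exponent defined in \eqref{eq:gamma}, and it stays bounded away from $0$ and $\infty$.
\end{enumerate}
\end{theorem}

Thus the conjecture of \cite{NPS} holds, and cutoff extends well beyond the conjectured range. To our knowledge, the window and the profile in Corollary~\ref{cor:main} are new even for $k=2$.

Several related chains have been treated recently. Cutoff was proved for adjacent transpositions on a cycle by Defant \cite{Defant}, with a window of order at most $N^2\log\log N$, for inhomogeneous conductances by Tang and Yang \cite{TY}, for the overhand shuffle by Jiang \cite{JiangO}, and for a large class of exclusion processes by Hermon, Kozma and Salez \cite{HKS}. Gaussian profiles were found for exclusion on the circle by Lacoin \cite{LacoinP} and on tori by Chen \cite{Chen}, and for the Rudvalis shuffle by Jiang \cite{JiangR}.

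Our upper bound starts from the reduction used by Defant \cite{Defant}. One applies the entropy chain rule in a random order and conditions on the whole trajectories of the cards revealed so far. Conditioning of this kind goes back to Morris \cite{Morris}. The law of the next card then performs an averaging process on a moving random set. The main new ingredient is a Lyapunov function for this process, built from the Green function of one card. It works uniformly in $k$ and gives the relative entropy up to an additive $o(1)$. This identifies the law of the deck with an exponential tilt of the uniform measure, which is the kind of description obtained for exclusion in \cite{LacoinP}. The slow cards at the ends are removed by the censoring inequality of Peres and Winkler \cite{PW}, in the block form of \cite{NPS}, and are put back by exchanging trajectories. For Theorem~\ref{thm:boundary}(iii) we combine a law of large numbers for random matrix products with a lemma of Lacoin \cite{Lacoin}.

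\subsection{Structure of the paper}
Section~\ref{sec:prelim} contains the definitions and the estimates for one and two cards. Section~\ref{sec:properties} collects the monotonicity and correlation properties of block updates. Lower bounds are proved in Section~\ref{sec:lower}, and the sharp entropy bound in Section~\ref{sec:upper}. We prove Theorem~\ref{thm:boundary} in Section~\ref{sec:boundary}. In Section~\ref{sec:comparison} we prove Theorem~\ref{thm:main} by comparison with shuffles that have boundary moves, and we state an open question.

\section{Preliminaries on block shuffles}\label{sec:prelim}

Intervals of positions are intervals of integers, and $[n]=[1,n]$. For $\sigma$ in the symmetric group $\mathcal S_n$, the label of the card at position $x$ is $\sigma(x)$. The uniform measure on $\mathcal S_n$ is $\mu_n$, and $\Ent(\nu\mid\mu)$ denotes relative entropy. The letters $c,C$ stand for positive absolute constants, and inequalities are claimed for all sufficiently large decks. Inner products and norms of vectors are Euclidean unless indicated otherwise. For matrices, $\ip{\cdot}{\cdot}$ is the entrywise inner product.

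A \textbf{block shuffle} on $[n]$ is given by a family of intervals, called blocks, with independent Poisson clocks. When a block rings, its cards are rearranged uniformly. We write $\omega$ for the collection of all ring times, $\nu_t^\omega$ for the law at time $t$ given $\omega$ when starting from the identity, and $\nu_t=\E\nu^\omega_t$. By relabeling, the distance from equilibrium is $\TV{\nu_t-\mu_n}$ from every initial deck. The $\varepsilon$-mixing time is the infimum of the times at which this distance is below $\varepsilon$.

The $S_k$ shuffle with boundaries is obtained from the $S_k$ shuffle by adding, for $2\le i\le k-1$, the blocks $[1,i]$ and $[N-i+1,N]$ at rate
\[
\delta^{(k)}_i=\frac{k^2+3i^2-1}{4i^2-1}.
\]
These are the rates of \cite{NPS}, indexed by block length. We only use that $1\le\delta_i^{(k)}\le2k^2/i^2$.

Most of our work concerns an intermediate chain. For $2\le k\le n$ and an integer $0\le r<k/2$, the \textbf{$(n,k,r)$-shuffle} has the blocks
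\[
B_j=[j,j+k-1]\cap[n],\qquad 1-r\le j\le n-k+1+r,
\]
each at rate one. All of them have more than $k/2$ sites, and $r=0$ gives the $S_k$ shuffle. An interval $[x,y]\subseteq[n]$ with at most $\lceil k/2\rceil$ sites is contained in exactly
\begin{equation}\label{eq:count}
\min\{x+r,\ n+1-y+r,\ k-y+x,\ n-k+1+2r\}\ \ge\ r+1
\end{equation}
blocks. Let $q(x)\ge r+1$ be the number of blocks containing $x$, and put
\[
\kappa:=\frac{k(k^2-1)}{12},\qquad \lambda:=\lambda_{n,k}=\frac{\pi^2\kappa}{n^2},\qquad \beta:=\sqrt{\frac{\lambda}{r+1}} .
\]
Note that $k/n\le C\beta$.

\subsection{The spectrum of one card}
For $f\in\R^n$ and $B\subseteq[n]$, let $f_B$ be the average of $f$ over $B$. Let $\Pi_B$ be the orthogonal projection which replaces $f$ by $f_B$ on $B$ and leaves it unchanged elsewhere, and let $\Delta_B=\mathrm{Id}-\Pi_B$. One card of the $(n,k,r)$-shuffle has generator $-H$ and Dirichlet form $\cE$, where
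\[
H=\sum_B\Delta_B,\qquad \cE(f)=\sum_B\|\Delta_Bf\|^2=\sum_B\frac1{2|B|}\sum_{x,y\in B}(f(x)-f(y))^2 .
\]
Let $0=\lambda_0<\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of $H$. Write $\nabla f(x)=f(x+1)-f(x)$ for $x<n$, and consider the unit vector
\[
\phi(x):=\sqrt{2/n}\,\cos\big(\pi(x-\tfrac12)/n\big).
\]
Two sites at distance $d$ lie in at most $k-d$ blocks of length $k$. Hence these blocks contribute at most $\sum_{d<k}\frac{k-d}kd^2\|\nabla\phi\|^2=\kappa\|\nabla\phi\|^2\le\lambda$ to $\cE(\phi)$. A block of length $i$ at an end of the deck has $\|\Delta_B\phi\|^2\le Ci^5/n^5$. Therefore
\begin{equation}\label{eq:rayleigh}
\cE(\phi)\le\big(1+C(k/n)^3\big)\lambda ,
\end{equation}
and the same bound holds for the Dirichlet form of the shuffle with boundaries.

\begin{lemma}\label{lem:smooth}
There is a linear map $f\mapsto F$ on $\R^n$ such that
\[
\kappa\|\nabla F\|^2\le\cE(f)\qquad\text{and}\qquad\sum_xq(x)(f(x)-F(x))^2\le C\cE(f).
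\]
\end{lemma}

\begin{proof}
The weights $w_i=i(k-i)/(2\kappa)$, $0\le i\le k$, sum to one and are at most $C/k$. Put $F(j)=\sum_{i=1}^{k-1}w_if(j+i-1)$ for $j\le n-k+2$, and $F(j)=F(n-k+2)$ for larger $j$. For $1\le j\le n-k+1$,
\[
\nabla F(j)=\frac1\kappa\sum_{i=1}^k\Big(i-\frac{k+1}2\Big)f(j+i-1).
\]
The coefficients $i-(k+1)/2$ have sum zero and sum of squares $\kappa$. So $\kappa(\nabla F(j))^2\le\|\Delta_{B_j}f\|^2$, which proves the first bound.

The second sum equals $\sum_j\sum_{x\in B_j}(f(x)-F(x))^2$. Let $j^*$ be the point of $[n-k+1]$ closest to $j$, so that $B_j\subseteq B_{j^*}$. Cauchy--Schwarz gives $k(F(j^*)-f_{B_{j^*}})^2\le C\|\Delta_{B_{j^*}}f\|^2$, and so
\[
\sum_{x\in B_j}(f(x)-F(x))^2\le C\|\Delta_{B_{j^*}}f\|^2+2k^2\sum_{x,\,x+1\in B_{j^*}}(\nabla F(x))^2 .
\]
Each site lies in $B_{j^*}$ for at most $2k$ values of $j$, so the last terms add up to at most $C\cE(f)$. It remains to show that $r\|\Delta_Bf\|^2\le C\cE(f)$ for $B=B_1$ and $B=B_{n-k+1}$. This is trivial for $k<4$. Otherwise, cover $B$ by three subintervals with $\lceil k/2\rceil$ sites, the middle one sharing at least $k/8$ sites with each of the others. By \eqref{eq:count}, each such interval $J$ has $(r+1)\|\Delta_Jf\|^2\le\cE(f)$. The claim follows, since $|J\cap J'|(f_J-f_{J'})^2\le2\|\Delta_Jf\|^2+2\|\Delta_{J'}f\|^2$.
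\end{proof}

\begin{lemma}\label{lem:spectrum}
We have $\lambda_1\ge c\min(\lambda,r+1)$. If $\beta\to0$, then $\lambda_1=(1+O(\beta))\lambda$ and $\lambda_2\ge2\lambda_1$, and for every block $B$ and every $f$,
\begin{equation}\label{eq:sobolev}
(f_B-f_{[n]})^2\le\frac{C}{n\lambda}\,\cE(f).
\end{equation}
\end{lemma}

\begin{proof}
The form $\|\nabla F\|^2$ has eigenvalues $\theta_j=4\sin^2(\pi j/2n)$, $0\le j<n$. Requiring $F$ to be orthogonal to its first $j$ eigenvectors imposes at most $j$ linear conditions on $f$. By Lemma~\ref{lem:smooth}, the bound $\|f\|\le\|F\|+\|f-F\|$ and the min-max principle,
\[
\lambda_j^{-1/2}\le(\kappa\theta_j)^{-1/2}+C(r+1)^{-1/2}.
\]
For $j=1,2$ we have $\kappa\theta_j=(1+O(n^{-2}))j^2\lambda$. Together with $\lambda_1\le\cE(\phi)$ and \eqref{eq:rayleigh}, this gives the claims on the eigenvalues.

If $\beta\to0$, then $k\le n/2$ and $q(x)=\min(x+r,n+1-x+r,k)$. For $J=B$ or $J=[n]$, Cauchy--Schwarz and Lemma~\ref{lem:smooth} give
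\[
(f_J-F_J)^2\le\frac{C\cE(f)}{|J|^2}\sum_{x\in J}\frac1{q(x)}\le\frac{C\cE(f)}{k^2}\log\frac{2k}{r+1}\le\frac{Cn}{k^3}\cE(f),
\]
where we used $k/(r+1)\le C\beta^2(n/k)^2$. Moreover $(F_B-F_{[n]})^2\le n\|\nabla F\|^2\le n\cE(f)/\kappa$. This proves \eqref{eq:sobolev}.
\end{proof}

\subsection{The Green function}
Let $G$ be the symmetric matrix with $G\one=0$ and $HG=\mathrm{Id}-\Pi_{[n]}$. Regarding $q$ as a diagonal matrix, we have $H=q-A$ with $A(x,y)=\sum_{B\ni x,y}|B|^{-1}$. Define
\[
K:=G-q^{-1},\qquad K_1:=q^{-1}Aq^{-1},\qquad K_0:=K-K_1 .
\]
The matrix $K_1$ is symmetric with nonnegative entries. Directly from its definition,
\begin{equation}\label{eq:K1}
\|K_1\one\|_\infty\le\frac1{r+1},\qquad \|K_1\one_U\|_\infty\le\frac{2\max_B|B\cap U|}{k(r+1)}\quad\text{for all }U\subseteq[n].
\end{equation}
Let $\psi$ be a unit eigenvector of $H$ with eigenvalue $\lambda_1$.

\begin{lemma}\label{lem:green}
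If $\beta\to0$, then for all $x,y\in[n]$,
\[
|K_0(x,y)|\le\frac C{n\lambda},\qquad |\psi(x)|\le\frac C{\sqrt n},\qquad \sum_{B\ni x}\|\Delta_B\psi\|^2\le C\beta\lambda .
\]
\end{lemma}

\begin{proof}
The vector $p_x=A(x,\cdot)/q(x)$ is a mixture of uniform distributions on blocks, and $\one_{\{x\}}=p_x+H\one_{\{x\}}/q(x)$. Inserting this on both sides of $G$ gives
\[
K_0(x,y)=\ip{p_x}{Gp_y}-\frac1{nq(x)}-\frac1{nq(y)} .
\]
For $f=Gp_x$ we have $f_{[n]}=0$ and $\cE(f)=\ip{p_x}f\le\max_B|f_B|$. So \eqref{eq:sobolev} yields $\ip{p_x}{Gp_x}\le C/(n\lambda)$. The first bound follows, since $G$ is positive semidefinite and $1/q\le\beta^2/\lambda$. Next, $\psi=\lambda_1(q^{-1}+K_1+K_0)\psi$ gives $\|\psi\|_\infty\le C\beta^2\|\psi\|_\infty+C/\sqrt n$, and hence the second bound.

Finally, write $\phi=\alpha\psi+g$ with $g\perp\psi,\one$. As $\lambda_2\ge2\lambda_1$,
\[
\tfrac12\cE(g)\le\cE(g)-\lambda_1\|g\|^2=\cE(\phi)-\lambda_1\le C\beta\lambda .
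\]
In particular $\|g\|^2\le C\beta$ and $|\alpha|\ge1/2$. Since $\sum_{B\ni x}\|\Delta_B\phi\|^2\le Ck^4/n^3\le C\beta\lambda$, the third bound follows.
\end{proof}

\subsection{Meeting of two cards}
Two cards \textbf{meet} when a block containing both of them rings. For $x\neq y$, let $\mathsf s_t(x,y)$ be the probability that the cards starting at $x$ and $y$ have not met by time $t$. Set $\mathsf s_t(x,x)=0$.

\begin{lemma}\label{lem:meet}
We have $\sum_{x,y}\mathsf s_t(x,y)^2\le n(n-1)e^{-2\lambda_1t}$. If $\beta\to0$ and $\lambda_1t\ge1$, then for every block $B$ the average of $\mathsf s_t$ over $B\times[n]$ is at most $Ce^{-\lambda_1t}$.
\end{lemma}

\begin{proof}
Let $v_t(x,y)$ be the expected sign of the difference of the two positions at time $t$. The cards keep their order until they meet, and are exchangeable afterwards. Hence $|v_t|=\mathsf s_t$. A ring of $B$ acts on antisymmetric functions of two positions as $\Pi_B\otimes\Pi_B$. So $v_t=e^{-tH_2}v_0$, where
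\[
H_2=\sum_B(\mathrm{Id}-\Pi_B\otimes\Pi_B)=H\otimes\mathrm{Id}+\sum_B\Pi_B\otimes\Delta_B\ \ge\ H\otimes\mathrm{Id}.
\]
The antisymmetric functions are the orthogonal sum of two invariant subspaces. One is $\{f\otimes\one-\one\otimes f:f\perp\one\}$, where $H_2$ acts as $H$ does on $f$. The other is contained in $\one^\perp\otimes\one^\perp$. On both we have $H_2\ge\lambda_1$, which proves the first claim. For $\lambda_1t\ge1$ it also follows that
\[
\sum_y\cE(\mathsf s_t(\cdot,y))\le\sum_y\cE(v_t(\cdot,y))\le\ip{v_t}{H_2v_t}\le n^2\lambda_1e^{-2\lambda_1t}.
\]
Now apply \eqref{eq:sobolev} to $\mathsf s_t(\cdot,y)$, average over $y$, and use Cauchy--Schwarz.
\end{proof}

\section{Properties preserved by block updates}\label{sec:properties}

The \textbf{height function} of $\sigma\in\mathcal S_n$ is $h_\sigma(x,y)=\#\{z\le x:\sigma(z)\le y\}-xy/n$. We order $\mathcal S_n$ by pointwise comparison of height functions, so that the identity is the largest element. We write $\nu\preceq\nu'$ if $\nu(g)\le\nu'(g)$ for all increasing $g$. Summation by parts shows that
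\begin{equation}\label{eq:W}
W(\sigma):=\sqrt n\sum_x\phi(x)\phi(\sigma(x))=\sqrt n\sum_{x,y<n}\nabla\phi(x)\nabla\phi(y)h_\sigma(x,y),
\end{equation}
so $W$ is increasing.

For a sequence $\mathbf B=(J_1,\dots,J_\ell)$ of intervals, let $\nu_{\mathbf B}$ be the law obtained from the identity by shuffling them in this order. One card then has transition matrix $P=\Pi_{J_1}\cdots\Pi_{J_\ell}$, and
\[
\nu_{\mathbf B}(W)=\sqrt n\,Z(P),\qquad\text{where }Z(P):=\ip\phi{P\phi}.
\]
For a block shuffle, let $P_{s,t}$ be the product corresponding to the rings between times $s$ and $t$, and let $Z_{s,t}=Z(P_{s,t})$.

\subsection{The censoring inequality}
A \textbf{censoring} of $\mathbf B$ is obtained by replacing each interval by a finite, possibly empty, sequence of its subintervals. The next lemma is a form of the censoring inequality of \cite{PW}, \cite[Proposition 3.6]{Lacoin} and \cite[Lemma 3.2]{NPS}. We include the short proof.

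\begin{lemma}\label{lem:censor}
The density of $\nu_{\mathbf B}$ is increasing. If $\mathbf B'$ is a censoring of $\mathbf B$, then $\nu_{\mathbf B}\preceq\nu_{\mathbf B'}$. Moreover, $\nu_{\mathbf B}$ is at least as close to $\mu_n$ as $\nu_{\mathbf B'}$, both in total variation and in relative entropy.
\end{lemma}

\begin{proof}
Let $T_J$ be the orthogonal projection in $L^2(\mu_n)$ which averages over the rearrangements of the cards in $J$. We claim that for increasing $f$ and $g$, the function $T_Jf$ is increasing and $\mu_n(fT_Jg)\le\mu_n(fg)$.

Let first $J=\{x,x+1\}$, and write $M(x,y)=h_\sigma(x,y)+xy/n$. The two ways of sorting the cards in $J$ replace $M(x,y)$ by
\[
\min\{M(x-1,y)+1,M(x+1,y)\}\quad\text{and}\quad\max\{M(x-1,y),M(x+1,y)-1\}.
\]
Both maps preserve the order, so $T_Jf$ is increasing. The inequality holds because the two arrangements are comparable, so that $f$ and $g$ order them in the same way. For a general interval, $T_J$ is a limit of products of these projections, and the claim follows.

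The density of $\nu_{\mathbf B}$ is $T_{J_\ell}\cdots T_{J_1}(n!\,\one_{\{\mathrm{id}\}})$. By the claim it is increasing, and deleting a factor can only increase $\nu_{\mathbf B}(g)$ for increasing $g$. Since $T_J=T_JT_{J'}$ for $J'\subseteq J$, every censoring is obtained by deleting factors. Finally, let $f$ be the density of $\nu_{\mathbf B}$. Testing $\nu_{\mathbf B}\preceq\nu_{\mathbf B'}$ on the set $\{f>1\}$ gives the comparison in total variation. For the entropy, use $\Ent(\nu_{\mathbf B'}\mid\mu_n)\ge\nu_{\mathbf B'}(g)-\log\mu_n(e^g)$ with $g=\log(f+\varepsilon)$, and let $\varepsilon\to0$.
\end{proof}

\subsection{Negative correlations}
As in \cite{NPS}, we bound variances by negative dependence. We use it only for a fixed sequence of updates.

\begin{lemma}\label{lem:var}
For every $\mathbf B$ we have $\Var_{\nu_{\mathbf B}}(W)\le16$. In particular, $\Var_{\mu_n}(W)\le16$.
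\end{lemma}

\begin{proof}
Fix $y$. We show by induction that the indicators of the events $\{\sigma(x)\le y\}$, $x\in[n]$, have nonpositive pairwise covariances. Suppose that this holds, and shuffle $J$. A covariance between a site in $J$ and a site outside becomes an average of old covariances. Let $S$ be the sum of the indicators in $J$. By the induction hypothesis and Cauchy--Schwarz, $\Var S\le\E S-(\E S)^2/|J|$. This says that $\E[S(S-1)]/(|J|(|J|-1))\le(\E S/|J|)^2$, which is the claim for two sites in $J$.

Hence $h_\sigma(x,y)$ has standard deviation at most $\sqrt n/2$. We conclude by \eqref{eq:W}, as $\sum_x|\nabla\phi(x)|\le\sqrt{8/n}$.
\end{proof}

\subsection{Monotone profiles}
Let $\mathcal C$ be the cone of nonincreasing vectors in $\R^n$ with sum zero. It contains $\phi$ and is preserved by $\Pi_J$ for every interval $J$. For $f\in\mathcal C$, the function $h_f(x)=\sum_{z\le x}f(z)$ is concave and vanishes at $0$ and $n$. Thus
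\begin{equation}\label{eq:concave}
\frac{\min(x,n-x)}{2n}\|f\|_1\le h_f(x)\le\frac12\|f\|_1 .
\end{equation}
For $f,g\in\mathcal C$ we have $\ip fg=\sum_{x<n}h_f(x)|\nabla g(x)|$. In particular,
\begin{equation}\label{eq:l1}
c\|f\|_1\le\sqrt n\,\ip f\phi\le C\|f\|_1 .
\end{equation}

\begin{lemma}\label{lem:cone}
Let $P$ and $P'$ be the one-card matrices of $\mathbf B$ and $\mathbf B'$, and let $\Gamma$ be a matrix with entries in $[0,M/n]$. Then
\[
Z(PP')\ge cZ(P)Z(P'),\qquad Z(P\Gamma P')\le CMZ(P)Z(P'),\qquad \nu_{\mathbf B}(h_\sigma(x,y))\le CnZ(P).
\]
\end{lemma}

\begin{proof}
Put $f=P^{\mathsf T}\phi$ and $g=P'\phi$. By \eqref{eq:concave} and \eqref{eq:l1}, $h_f\ge cZ(P)h_\phi$. So $\ip fg\ge cZ(P)\ip\phi g$, which is the first bound. The second follows from $\ip f{\Gamma g}\le M\|f\|_1\|g\|_1/n$. For the third, let $g'=P(\one_{[x]}-\frac xn\one)\in\mathcal C$. Then
\[
\nu_{\mathbf B}(h_\sigma(x,y))=h_{g'}(y)\le C\sqrt n\,\ip{g'}\phi=C\sqrt n\,h_f(x)\le CnZ(P).\qedhere
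\]
\end{proof}

\section{Lower bounds on the mixing time}\label{sec:lower}

We use $W$ as a distinguishing statistic in the spirit of \cite{Wilson}, conditionally on the clocks.

\begin{lemma}\label{lem:lower}
If a sequence of block shuffles and times satisfies $\sqrt n\,Z_{0,t}\to\infty$ in probability, then $\TV{\nu_t-\mu_n}\to1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:var}, $\mu_n(W\ge M)\le16/M^2$, while $\nu^\omega_t(W\ge M)\ge1-16/M^2$ whenever $\sqrt nZ_{0,t}\ge2M$. Let $n\to\infty$ and then $M\to\infty$.
\end{proof}

\begin{proposition}\label{prop:lower}
There is a constant $C_1$ with the following property. If $k=o(N)$ and $\sqrt N\exp(-(1+C_1k/N)\lambda_{N,k}t)\to\infty$, then $d(t)\to1$ and $d'(t)\to1$.
\end{proposition}

\begin{proof}
Let $w(x)=\sin(\pi(x-k)/(N-2k))$ for $k\le x\le N-k$, and $w(x)=0$ for all other integers. For $f\in\mathcal C$, put $Y(f)=\sum_xw(x)h_f(x)$. By \eqref{eq:concave} and \eqref{eq:l1}, $Y(f)$ is comparable to both $N\|f\|_1$ and $N^{3/2}\ip f\phi$.

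Consider the process $f_t=P_{0,t}^{\mathsf T}\phi$, with generator $\cL$. A ring of $[i,j]$ replaces $h_f$ by its linear interpolation on $[i-1,j]$. So it decreases $Y$, by at most $k\|f\|_1\le C(k/N)Y$. The boundary blocks do not affect $h_f(x)$ for $k<x<N-k$, and for such $x$ the drift of $h_f(x)$ is
\[
\mathcal Dh_f(x):=\sum_{d=1}^{k-1}\frac{k-d}k\big(h_f(x+d)+h_f(x-d)-2h_f(x)\big).
\]
Within distance $k$ of its support, $w$ is at least the untruncated sine. Hence $\mathcal Dw\ge-\lambda_{N-2k,k}\,w$ on the support of $w$, and trivially also off the support. Since $\mathcal D$ is symmetric and $h_f\ge0$, we get $\cL Y\ge-\lambda_{N-2k,k}Y$. By the bound on the jumps, $\cL(1/Y)\le(1+C_1k/N)\lambda_{N,k}/Y$. Therefore
\[
\E[1/Z_{0,t}]\le C\exp\big((1+C_1k/N)\lambda_{N,k}t\big),
\]
and we conclude by Markov's inequality and Lemma~\ref{lem:lower}.
\end{proof}

\section{Upper bounds on the relative entropy}\label{sec:upper}

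In this section we consider the $(n,k,r)$-shuffle and set $\cH(t):=\E\Ent(\nu_t^\omega\mid\mu_n)$.

\begin{proposition}\label{prop:entropy}
The following bounds hold.
\begin{enumerate}
\item[(a)] $\cH(t)\le n(1+\log n)e^{-\lambda_1t}$ for all $t\geq 0$.
\item[(b)] If $\beta\to0$ and $\lambda t=\theta\log n$ for a fixed $\theta\in(\frac12,1)$, then $\cH(t)\to0$.
\item[(c)] If $\beta\log n\to0$ and $\sqrt ne^{-\lambda t}\to a\in[0,\infty)$, then $\limsup\cH(t)\le a^2/2$.
\end{enumerate}
\end{proposition}

\subsection{Revealing the cards}
We begin with the reduction of \cite[Section 3]{Defant}, adapted to blocks. Fix $m\in[n]$. Let $U_0$ be a uniformly chosen set of $m$ cards, independent of the shuffle, and call these cards \textbf{hidden}. The set $U_t$ of their positions is a uniform $m$-subset of $[n]$ at every time $t$. For $i\in U_0$, let $Q_t(i,\cdot)$ be the law of the position of card $i$ at time $t$, given $\omega$, $U_0$ and the trajectories of all cards which are not hidden.

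Under this conditioning, a ring of $B$ at time $t$ maps $U_{t-}\cap B$ onto $U_t\cap B$ by a uniform bijection, independently for different rings. Hence $Q_t$ is a doubly stochastic matrix on $U_0\times U_t$. Put
\[
f^i_t:=Q_t(i,\cdot)-\one_{U_t}/m .
\]
Each pair $(U_t,f_t^i)$ evolves as the following Markov process, whose generator we now denote by $\cL$. The state $(U,f)$ consists of an $m$-set and a vector with sum zero supported on it. When $B$ rings, $U\cap B$ is replaced by a uniform subset of $B$ of the same size, and the new vector takes the value $f_{U\cap B}$ on this subset. Nothing changes outside $B$.

\begin{lemma}\label{lem:chain}
Let $\cH_m(t)$ be the expectation of $\frac1m\sum_{i\in U_0}\Ent(Q_t(i,\cdot)\mid\one_{U_t}/m)$. Then
\[
\cH(t)\le\sum_{m=1}^n\cH_m(t)\qquad\text{and}\qquad\cH_m(t)\le(1+\log n)e^{-\lambda_1t}.
\]
\end{lemma}

\begin{proof}
Apply the chain rule to $\Ent(\nu_t^\omega\mid\mu_n)$, revealing the final positions of the cards in a uniformly random order. By convexity, each term can only grow if we also condition on the trajectories of the revealed cards. This is the first bound.

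Exchanging two hidden cards $i,j$ from their first meeting onwards preserves the conditional law. So $\TV{Q_t(i,\cdot)-Q_t(j,\cdot)}$ is at most the conditional probability that they have not met. Since $\one_{U_t}/m$ is the average of the rows of $Q_t$, Lemma~\ref{lem:meet} and Cauchy--Schwarz show that $\TV{Q_t(i,\cdot)-\one_{U_t}/m}$ has mean at most $e^{-\lambda_1t}$ when $i$ is uniform in $U_0$. Finally, every probability vector $p$ on $m$ points satisfies $\sum_xp_x\log(mp_x)\le(1+\log m)\sum_x(p_x-1/m)_+$.
\end{proof}

This proves Proposition~\ref{prop:entropy}(a). For the rest of the section, assume that $\beta\to0$. We will use the second bound of Lemma~\ref{lem:chain} only for $m<n^{2/5}$. So let $m\ge n^{2/5}$ and $\rho=m/n$. All estimates below are uniform in such $m$.

\subsection{A Lyapunov function}
The norm of $f$ decreases only when hidden cards meet. For small $k$, there is thus no Poincar\'e inequality for a typical fixed $U$. We work instead with
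\begin{equation}\label{eq:Psi}
\Psi(U,f):=-\frac12\sum_{x,y\in U}K(x,y)(f(x)-f(y))^2=\ip f{Kf}-\sum_xf(x)^2(K\one_U)(x).
\end{equation}
Let $\eta_0=\beta+n^{-1/20}$ and $\eta=C_0\eta_0$ for a large absolute constant $C_0$, and define
\[
V(U,f):=\frac{\lambda_1}\rho\Psi(U,f)+\eta\|f\|^2 .
\]

For $\theta\in\{0,\frac12,1\}$, let $R_\theta=\lambda_1K_0-\theta\psi\psi^{\mathsf T}$. By Lemma~\ref{lem:green}, its entries are at most $C/n$ in absolute value. Write $n_B=|U\cap B|$. We call $U$ \textbf{good} if $n_B\le2\rho k+\log^2n$ for all blocks $B$, and if
\[
|\ip{\one_U-\rho\one}g|\le\|g\|_\infty\sqrt m\log n
\]
whenever $g$ is a row of $K_0$ or the entrywise product of two rows of some $R_\theta$. Chernoff bounds for sampling with replacement remain valid without replacement \cite[Theorem 4]{H63}. So a uniform $m$-set is good with probability at least $1-e^{-c\log^2n}$.

\begin{lemma}\label{lem:static}
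Let $U$ be good, and let $f$ be supported on $U$. Then
\[
\frac{\ip f\psi^2}\rho\le V(U,f)\le2\eta\|f\|^2+\min\Big\{\|f\|^2,\ \frac{\|f\|^2}2+\frac{\ip f\psi^2}{2\rho},\ \frac{\lambda_1}\rho\ip f{K_0f}\Big\}.
\]
\end{lemma}

\begin{proof}
Let $K_*=1/(n\lambda)+1/(k(r+1))$. By \eqref{eq:K1} and Lemma~\ref{lem:green}, all entries of $K$ are $O(K_*)$. We have $n\beta^2/k\le n^{1/3}$: use $\beta\le1$ if $k\ge n^{2/3}$, and $\beta^2\le k^3/n^2$ otherwise. Hence
\begin{equation}\label{eq:small1}
\frac\lambda\rho K_*\max_Bn_B\le2\Big(\frac kn+\beta^2\Big)+\Big(1+\frac{n\beta^2}k\Big)\frac{\log^2n}m\le C\eta_0 .
\end{equation}
Next, $K_0\one=-(q^{-1}+K_1)\one$ has entries $O(\beta^2/\lambda)$. With \eqref{eq:K1}, \eqref{eq:small1} and the goodness of $U$, this gives
\begin{equation}\label{eq:small2}
\frac\lambda\rho\big(\|K_0\one_U\|_\infty+\|K_1\one_U\|_\infty\big)\le C\eta_0 .
\end{equation}
Since $|\ip f{K_1f}|\le\|K_1\one_U\|_\infty\|f\|^2$, we obtain from \eqref{eq:Psi} that
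\begin{equation}\label{eq:PsiK0}
\frac{\lambda_1}\rho\Psi(U,f)=\frac{\lambda_1}\rho\ip f{K_0f}+O(\eta_0)\|f\|^2 .
\end{equation}

We claim that for $R=R_\theta$, every eigenvalue $\tau$ of the $U\times U$ submatrix of $R/\rho$ lies within $\eta_0$ of zero or of the spectrum of $R$. Let $D$ be the diagonal matrix of $\one_U$. As $U$ is good, the entries of $M=R(D-\rho\,\mathrm{Id})R$ are bounded in absolute value by $\rho\epsilon/n$, where $\epsilon=C\log n/\sqrt m$. Take a unit vector $e$ supported on $U$ with $DRe=\rho\tau e$, and put $g=Re$. Then
\[
\rho\|\tau g-Rg\|=\|Me\|\le\rho^{3/2}\epsilon,\qquad \rho^2\tau^2-\rho\|g\|^2=\ip e{Me}\le\rho^2\epsilon .
\]
So either $\tau^2\le2\epsilon$, or $g\ne0$ and $\|\tau g-Rg\|\le\sqrt\epsilon\|g\|$. Since $\sqrt{2\epsilon}\le n^{-1/20}$, the claim follows.

By \eqref{eq:K1}, $R_\theta$ is within $O(\beta^2)$ of $\lambda_1G-\theta\psi\psi^{\mathsf T}$ in operator norm. The latter matrix has the eigenvalue $1-\theta$, and its other eigenvalues lie in $[0,\frac12]$. Up to errors $O(\eta_0)\|f\|^2$, the claim therefore gives
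\[
\ip f{R_1f}/\rho\ge0,\qquad\ip f{R_0f}/\rho\le\|f\|^2,\qquad\ip f{R_{1/2}f}/\rho\le\|f\|^2/2 .
\]
Combine this with \eqref{eq:PsiK0} and take $C_0$ large.
\end{proof}

The next lemma is the key step.

\begin{lemma}\label{lem:drift}
For every state $(U,f)$ with $U$ good, $\cL V(U,f)\le-2\lambda_1\|f\|^2$. For every state,
\[
\cL\ip f\psi=-\lambda_1\ip f\psi\qquad\text{and}\qquad0\le\cL\big(\ip f\psi^2\big)+2\lambda_1\ip f\psi^2\le C\beta\lambda\|f\|^2 .
\]
\end{lemma}

\begin{proof}
Let $\ell_B=\sum_{x\in U\cap B}(f(x)-f_{U\cap B})^2$, so that $\cL\|f\|^2=-\sum_B\ell_B$. Put $g(x,y)=\one_U(x)\one_U(y)(f(x)-f(y))^2$. Then
\[
\Psi=-\tfrac12\ip Kg,\qquad\sum_{x,y}g(x,y)=2m\|f\|^2,\qquad\sum_{x,y\in B}g(x,y)=2n_B\ell_B .
\]
Let $f'$ and $g'$ be the values after a ring of $B$. Then $g'=g$ on $B^c\times B^c$ and $g'=0$ on $B\times B$. For $y\in U\setminus B$, the mean of $g'(x,y)$ does not depend on $x\in B$, and $\sum_{x\in B}g'(x,y)=\sum_{x\in B}g(x,y)-\ell_B$. Write $K(B,y)$ and $K(B,B)$ for the averages of $K$ over $B\times\{y\}$ and $B\times B$. It follows that
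\[
\E\ip K{g'}=\ip{\Pi_BK\Pi_B}g-2\vartheta_B\ell_B,\qquad\vartheta_B:=n_BK(B,B)+\sum_{y\in U\setminus B}K(B,y).
\]
Substituting $\Pi_B=\mathrm{Id}-\Delta_B$ and summing over $B$, we get
\[
\cL\Psi=\ip{HK}g-\frac12\sum_B\ip{\Delta_BK\Delta_B}g+\sum_B\vartheta_B\ell_B .
\]
Now $HK=Aq^{-1}-\Pi_{[n]}$, so
\[
\ip{HK}g\le-2\rho\|f\|^2+\frac4{k(r+1)}\sum_Bn_B\ell_B .
\]
The matrix $\Delta_BK\Delta_B$ is supported on $B\times B$ and has entries $O(K_*)$. Also $|\vartheta_B|\le\|K\one_U\|_\infty+CK_*n_B$. For good $U$, the bounds \eqref{eq:small1} and \eqref{eq:small2} thus give
\[
\frac{\lambda_1}\rho\cL\Psi\le-2\lambda_1\|f\|^2+C\eta_0\sum_B\ell_B .
\]
For large $C_0$, the last term is absorbed by $\eta\cL\|f\|^2$. This proves the first claim.

The second claim holds because $\E f'=\Pi_Bf$. The vector $f'-f$ is supported on $B$, has sum zero, and has norm at most $2\|f\one_B\|$. Hence
\[
\cL\big(\ip f\psi^2\big)+2\lambda_1\ip f\psi^2=\sum_B\E\ip{f'-f}{\Delta_B\psi}^2\le4\sum_xf(x)^2\sum_{B\ni x}\|\Delta_B\psi\|^2,
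\]
and Lemma~\ref{lem:green} gives the third claim.
\end{proof}

\subsection{Proof of Proposition \ref{prop:entropy}}
We use the time variable $u=\lambda_1t$, and set
\[
X(u)=\E\sum_{i\in U_0}\|f^i_t\|^2,\qquad v(u)=\E\sum_{i\in U_0}V(U_t,f^i_t),\qquad b(u)=\frac1\rho\,\E\sum_{i\in U_0}\ip{f^i_t}\psi^2 .
\]

\begin{lemma}\label{lem:decay}
Uniformly in $\frac13\log n\le u\le\log n$, we have $X(u)\le n^{o(1)}e^{-2u}$. If $\beta\log n\to0$, then $X(u)\le Ce^{-2u}$ in this range. If in addition $\rho$ is bounded away from zero, then $X(u)\le(1+o(1))e^{-2u}$.
\end{lemma}

\begin{proof}
The function $X$ is nonincreasing, and $X(0)=m-1$. The $U_0\times U_t$ matrix $\bar Q$ with rows $f^i_t$ has operator norm at most one, since $Q_t$ is doubly stochastic. This has two consequences. First, $b(u)\le\rho^{-1}\E\|\psi\one_{U_t}\|^2=1$. Second, in terms of the Hilbert--Schmidt norm, Lemma~\ref{lem:green} gives
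\[
\frac{\lambda_1}\rho\sum_i\ip{f^i_t}{K_0f^i_t}\le C\|\bar Q^{\mathsf T}\bar Q\|_{\mathrm{HS}}\le C\|\bar Q\|_{\mathrm{HS}},
\]
and the right-hand side has mean at most $C\sqrt X$.

All quantities in Lemmas~\ref{lem:static} and~\ref{lem:drift}, as well as $1/\lambda_1$, are bounded by a fixed power of $n$. So the event that $U_t$ is not good contributes an error of at most $\zeta:=n^{-10}$, and we obtain
\begin{gather}
b-\zeta\le v\le2\eta X+\min\big\{X,\ \tfrac12(X+b),\ C\sqrt X\big\}+\zeta,\label{eq:ode1}\\
v'\le-2X+\zeta,\qquad0\le b'+2b\le C\beta X/\rho .\label{eq:ode2}
\end{gather}

Whenever $v\ge1$, the third entry of the minimum gives $v'\le-c\min(v^2,v/\eta)$. Since $v(0)\le2n$, integrating shows that for every $M\ge1$,
\[
v(u)\le M\qquad\text{for all }u\ge C(M^{-1}+\eta\log n).
\]
The first entry gives $v'\le-2v/(1+2\eta)+3\zeta$. Moreover, $2\delta X(u+\delta)\le v(u)+2\zeta$ for $\delta\in(0,1]$, by \eqref{eq:ode2}, the bound $v\geq-\zeta$ and the monotonicity of $X$. As $\eta\to0$, Gronwall's lemma now gives the first assertion. If $\beta\log n\to0$, then $\eta\log n\to0$, and the same three facts show that for every fixed $\delta>0$,
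\begin{equation}\label{eq:uptoC}
\max\{v(u),X(u)\}\le C_\delta e^{-2u}\qquad\text{for }\delta\le u\le\log n .
\end{equation}
This contains the second assertion.

Suppose in addition that $\rho$ is bounded away from zero. By \eqref{eq:ode2}, \eqref{eq:uptoC} and $b(\delta)\le1$, we have $e^{2u}b(u)\le e^{2\delta}+CC_\delta\beta\rho^{-1}\log n$ for $\delta\le u\le\log n$. As $\delta$ is arbitrary, $b(u)\le(1+o(1))e^{-2u}$ for $1\le u\le\log n$. Next, let $y=v-b\ge-\zeta$. By \eqref{eq:ode2} and the second entry in \eqref{eq:ode1},
\begin{equation}\label{eq:y}
y'\le-2(X-b)+\zeta\le-4y+8\eta X+5\zeta .
\end{equation}
Starting at $u=1$ and using \eqref{eq:uptoC}, we get $y(u)\le Ce^{-4u}+C\eta e^{-2u}+2\zeta$ for $u\le\log n$. For $u$ in the stated range, integrating the first inequality of \eqref{eq:y} over $[u-\delta,u]$ now gives
\[
X(u)\le\frac1\delta\int_{u-\delta}^uX\le\frac1\delta\int_{u-\delta}^ub+o(e^{-2u})\le(e^{2\delta}+o(1))e^{-2u}.
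\]
Letting $\delta\to0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:entropy}(b) and (c)]
Given the process, choose $i\in U_0$ and $x\in U_t$ uniformly and independently, and put $\xi=mf^i_t(x)\ge-1$. With $\varphi(z)=(1+z)\log(1+z)-z\le z^2$, we have
\[
\cH_m(t)=\E\varphi(\xi)\le\E\xi^2=X(u).
\]
In case (b), $u=(\theta+o(1))\log n$. By Lemmas~\ref{lem:chain} and~\ref{lem:decay},
\[
\cH(t)\le n^{2/5-\theta+o(1)}+n^{1-2\theta+o(1)}\to0 .
\]

In case (c) we may assume $a>0$, since $\cH$ is nonincreasing in time. Then $ne^{-2u}\to a^2$ by Lemma~\ref{lem:spectrum}. Fix $\rho_0>0$. The terms with $m<n^{2/5}$ contribute $o(1)$ to $\sum_m\cH_m(t)$, and those with $n^{2/5}\le m<\rho_0n$ contribute at most $C\rho_0a^2$. It therefore suffices to show that $\cH_m(t)\le(\frac12+o(1))e^{-2u}$ uniformly in $m\ge\rho_0n$.

Let $\chi=ne^{-u}\psi(i)\psi(x)$, so that $|\chi|\le Ce^{-u}$. Lemma~\ref{lem:drift} gives $\E[\ip{f^j_t}\psi\mid U_0]=e^{-u}(\psi(j)-\psi_{U_0})$ for $j\in U_0$. Hence
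\[
\E[\xi\chi]=\frac{e^{-2u}}\rho\,\E\|\Delta_{U_0}\psi\|^2=\frac{e^{-2u}}\rho\cdot\frac{m-1}{n-1}=(1+o(1))e^{-2u}.
\]
The variables $\rho^{-1}\|\psi\one_{U_0}\|^2$ and $\rho^{-1}\|\psi\one_{U_t}\|^2$ have mean one and variance $O(1/m)$, so $\E\chi^2\le(1+o(1))e^{-2u}$. By Lemma~\ref{lem:decay}, it follows that $\E(\xi-\chi)^2=o(e^{-2u})$. For fixed $\delta>0$ we deduce that $\E[\xi^2;|\xi|>\delta]\le4\E(\xi-\chi)^2=o(e^{-2u})$. Since $\varphi(z)\le(\frac12+\delta)z^2$ for $|z|\le\delta$ when $\delta$ is small, we conclude.
\end{proof}

\subsection{From entropy to the profile}
For $a\ge0$, let $\mu_{n,a}$ be the probability measure with density $g_a=e^{aW}/\mu_n(e^{aW})$ with respect to $\mu_n$. Since $\phi$ is a unit vector with sum zero and $n\|\phi\|_\infty^4\to0$, Hoeffding's combinatorial central limit theorem \cite{H51} shows that $W$ converges in law to $\mathcal N$ under $\mu_n$. A transposition changes $W$ by at most $C/\sqrt n$. Revealing $\sigma(1),\sigma(2),\dots$ and applying Azuma's inequality, we get $\mu_n(e^{aW})\le e^{Ca^2}$ for all $a$. So $e^{aW}$ is uniformly integrable, and
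\begin{equation}\label{eq:tilt}
\mu_n(e^{aW})\to e^{a^2/2},\qquad\mu_n\big((1-pg_a)_+\big)\to\Theta(p,a).
\end{equation}

\begin{corollary}\label{cor:tilt}
If $\beta\log n\to0$ and $\sqrt ne^{-\lambda t}\to a\in[0,\infty)$, then $\E\TV{\nu_t^\omega-\mu_{n,a}}\to0$. In particular, $\TV{\nu_t-\mu_n}\to\Theta(1,a)$.
\end{corollary}

\begin{proof}
By Jensen's inequality and \eqref{eq:rayleigh},
\[
\nu_t(W)=\sqrt n\,\ip\phi{e^{-tH}\phi}\ge\sqrt ne^{-t\cE(\phi)}\ge a-o(1).
\]
Proposition~\ref{prop:entropy}(c) and \eqref{eq:tilt} then give
\[
\E\Ent(\nu_t^\omega\mid\mu_{n,a})=\cH(t)-a\,\nu_t(W)+\log\mu_n(e^{aW})\le\frac{a^2}2-a^2+\frac{a^2}2+o(1).
\]
We conclude by Pinsker's inequality and \eqref{eq:tilt}.
\end{proof}

\section{Cutoff in the presence of boundary moves}\label{sec:boundary}

We now prove Theorem~\ref{thm:boundary}. Cutoff for an arbitrary sequence $k(N)$ follows from (i) and (iii) by passing to subsequences along which $k/N$ converges. Let $r^*=\lfloor(k-1)/2\rfloor$. Since $\delta^{(k)}_i\ge1$, the $(N,k,r^*)$-shuffle is obtained from the shuffle with boundaries by deleting rings. As $r^*+1\ge k/2$, it has $\beta\le Ck/N$.

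\subsection{Blocks of length $o(N)$}
By Lemma~\ref{lem:censor}, the entropy bounds of Proposition~\ref{prop:entropy} for the $(N,k,r^*)$-shuffle also hold for the shuffle with boundaries. Part (i) follows from Proposition~\ref{prop:entropy}(b), Pinsker's inequality and Proposition~\ref{prop:lower}. The only facts about the dynamics used in the proof of Corollary~\ref{cor:tilt} are Proposition~\ref{prop:entropy}(c) and \eqref{eq:rayleigh}. So it applies to the shuffle with boundaries when $k=o(N/\log N)$. Taking $a=e^{-s}$ gives (ii).

\subsection{Blocks of macroscopic length}
Let $\alpha N\le k\le N-1$ for a fixed $\alpha>0$. In this subsection, constants may depend on $\alpha$. We divide all rates by $N$, which multiplies the mixing time by $N$. Let $L=\lceil8/\alpha\rceil$ and $x_i=\lceil iN/L\rceil$. The intervals $[x_{i-1}+1,x_i]$, $i\in[L]$, are called \textbf{cells}, and the array $(h_\sigma(x_i,x_j))_{1\le i,j<L}$ is the \textbf{skeleton} of $\sigma$. We use the following result.

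\begin{lemma}[Lemma 5.5 in \cite{Lacoin}]\label{lem:lacoin}
For every $L$ and $\varepsilon>0$ there is $\delta>0$ such that the following holds for all large $N$. If a probability measure $\nu$ on $\mathcal S_N$ has an increasing density and $\sum_{i,j=1}^{L-1}\nu(h_\sigma(x_i,x_j))\le\delta\sqrt N$, then the laws of the skeleton under $\nu$ and under $\mu_N$ are within $\varepsilon$ in total variation.
\end{lemma}

Call a time interval \textbf{covering} if every cell is contained in a block which rings during it. By \eqref{eq:count}, the blocks containing a given cell have total rate at least $\alpha/2$. So an interval of length one is covering with probability at least $c$. The rings in a covering interval can be censored to one shuffle of each cell. The resulting one-card matrix $\Gamma$ has entries at most $2L/N$.

Put $\Lambda_{s,t}=-\log Z_{s,t}\ge0$. By Lemma~\ref{lem:censor} applied to $W$, enlarging the time interval can only increase $\Lambda_{s,t}$.

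\begin{lemma}\label{lem:lln}
The limit
\begin{equation}\label{eq:gamma}
\gamma_{N,k}:=\lim_{t\to\infty}\frac1t\,\E\Lambda_{0,t}
\end{equation}
exists and lies in $[c,C]$. Moreover, $\E|\Lambda_{0,t}-\gamma_{N,k}t|\le Ct^{2/3}$ for all $t\ge1$.
\end{lemma}

\begin{proof}
We first show that $\E\Lambda_{0,1}^2\le C$. For every interval $B$,
\[
Z(\Pi_B)=\|\Pi_B\phi\|^2\ge\sum_{x\notin B}\phi(x)^2\ge c\,\frac{N-|B|}N .
\]
Call a block large if it has more than $k/2$ sites. The other blocks form two nested families with disjoint supports. So between consecutive rings of large blocks, their product reduces to at most two factors $\Pi_B$ with $|B|\le N/2$. By Lemma~\ref{lem:cone},
\[
\Lambda_{0,1}\le C+\sum\Big(C+\log\frac N{N-|B|}\Big),
\]
where the sum runs over the rings of large blocks up to time one. Each large block has rate at most $8/N$. This compound Poisson sum has a bounded second moment, because
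\[
\frac{N-k+1}N\Big(C+\log\frac N{N-k}\Big)^2+\frac{16}N\sum_{j=1}^N\Big(C+\log\frac Nj\Big)^2=O(1).
\]

Next, let $0\le s\le t$. Lemma~\ref{lem:cone} gives $\Lambda_{0,t}\le\Lambda_{0,s}+\Lambda_{s,t}+C$. Let $\tau\geq 1$ be the first integer for which the time interval from $s+\tau-1$ to $s+\tau$ is covering. Then $\E\Lambda_{s,s+\tau}\le C$ by Wald's identity. If $s+\tau\le t$, censoring and Lemma~\ref{lem:cone} give
\[
\Lambda_{0,t}\ge\Lambda_{0,s}+\Lambda_{s+\tau,t}-C\ge\Lambda_{0,s}+\Lambda_{s,t}-\Lambda_{s,s+\tau}-2C .
\]
If $s+\tau>t$, the final bound holds by monotonicity. Hence
\begin{equation}\label{eq:additive}
\E|\Lambda_{0,t}-\Lambda_{0,s}-\Lambda_{s,t}|\le C .
\end{equation}
So $t\mapsto\E\Lambda_{0,t}$ is additive up to a bounded error. It follows that \eqref{eq:gamma} exists, that it is at most $C$, and that $|\E\Lambda_{0,t}-\gamma_{N,k}t|\le C$. Lemmas~\ref{lem:censor} and~\ref{lem:spectrum}, applied with $r=r^*$, give $\E Z_{0,t}\le e^{-ct}$. Thus $\gamma_{N,k}\ge c$ by Jensen's inequality.

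Finally, cut the time up to $t$ into pieces of length $T=t^{1/3}$ and one shorter piece. The corresponding values of $\Lambda$ are independent, with second moments at most $CT^2$. By \eqref{eq:additive}, $\E|\Lambda_{0,t}-\gamma_{N,k}t|\le C(t/T+\sqrt{tT})\le Ct^{2/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boundary}(iii)]
Let $t=\theta\log N/\gamma_{N,k}$ for a fixed $\theta>0$. By Lemma~\ref{lem:lln}, $Z_{0,t}=N^{-\theta+o(1)}$ in probability. If $\theta<1/2$, the distance at time $t$ tends to one by Lemma~\ref{lem:lower}.

Let $\theta>1/2$, and run the shuffle for three consecutive periods of lengths $\sqrt t$, $t$ and $\sqrt t$. With probability tending to one, the first and the last period are covering, and the middle one has $Z\le N^{-1/2}/\log N$. Fix such clocks, and censor each outer period to one shuffle of each cell. The resulting law $\nu$ has an increasing density. It is invariant under permuting labels within cells and under permuting positions within cells. So its density depends only on how many labels from each cell lie in each cell, that is, on the skeleton. By Lemmas~\ref{lem:censor} and~\ref{lem:cone}, $\nu(h_\sigma(x_i,x_j))\le C\sqrt N/\log N$. Lemma~\ref{lem:lacoin} gives $\TV{\nu-\mu_N}\to0$, uniformly over such clocks. By Lemma~\ref{lem:censor}, the distance at time $t+2\sqrt t$ tends to zero.
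\end{proof}

\section{Comparison with the $S_k$ shuffle without boundaries}\label{sec:comparison}

To prove Theorem~\ref{thm:main}, it suffices by compactness to consider sequences $k(N)$ and $t(N)$ with
\[
(1-e^{-t})^2\to p\in[0,1],\qquad\sqrt Ne^{-\lambda_{N,k}t}\to a\in[0,\infty],
\]
and to show that $d(t)\to\Theta(p,a)$. Let $\mathcal A$ be the event that both end blocks $[1,k]$ and $[N-k+1,N]$ ring by time $t$, so that $\P(\mathcal A)\to p$. Outside $\mathcal A$, the deck lies in the set $\mathcal F=\{\sigma:\sigma(1)=1\text{ or }\sigma(N)=N\}$, and $\mu_N(\mathcal F)\le2/N$. Hence
\begin{equation}\label{eq:ends}
\liminf d(t)\ge1-p .
\end{equation}
This settles the case $p=0$. From now on $p>0$, so that $t$ is bounded away from zero. We may assume that $k$ stays in one of the ranges
\begin{align*}
&\text{(I)}\ \ k\le\sqrt N,&&\text{(II)}\ \ \sqrt N<k\le N^{2/3}\log N,\\
&\text{(III)}\ \ N^{2/3}\log N<k\le N-N^{1/3},&&\text{(IV)}\ \ k>N-N^{1/3}.
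\end{align*}
In (III) and (IV) we have $a=0$. In (I) and (II), the case $a=\infty$ is covered by Proposition~\ref{prop:lower}. So we assume that $a<\infty$.

In range (I), this forces $t\to\infty$ and $p=1$. Corollary~\ref{cor:tilt} applies with $r=0$, since then $\beta\le N^{-1/4}$, and gives the result. In range (IV), on the event $\mathcal A$, censor everything except one ring of each end block. The resulting law is uniform on a product of two subgroups, which has
\[
\frac{k!^2}{(2k-N)!}=\Big(1-O\Big(\frac{(N-k)^2}N\Big)\Big)N!
\]
elements. So $\limsup d(t)\le1-p$, which matches \eqref{eq:ends}. It remains to treat (II) and (III).

\subsection{Removing and reinserting the slow cards}

\begin{proposition}\label{prop:glue}
In ranges (II) and (III), there is an event $\mathcal A'$, determined by the clocks and with $\P(\mathcal A')\to p$, on which the rings up to time $t$ have a censoring whose law $\tilde\nu^\omega$ satisfies
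\[
\E\big[\TV{\tilde\nu^\omega-\mu_{N,a}};\mathcal A'\big]\to0 .
\]
\end{proposition}

\begin{proof}
Let $r=\lceil\log^6N\rceil$, $n=N-2r$ and $I=[r+1,N-r]$. Replacing every block by its intersection with $I$ gives a copy of the $(n,k,r)$-shuffle on $I$. We call it the \textbf{inner shuffle}, and write $\sigma'$ for its state at time $t$. In range (II), it has $\beta\le C(\log N)^{-3/2}$ and $\sqrt ne^{-\lambda_{n,k}t}\to a$. In range (III), it has $\lambda_1\ge c\log^3N$ by Lemma~\ref{lem:spectrum}. Corollary~\ref{cor:tilt} and Proposition~\ref{prop:entropy}(a), respectively, give
\begin{equation}\label{eq:inner}
\E\TV{\P(\sigma'\in\cdot\mid\omega)-\mu_{n,a}}\to0 .
\end{equation}
Put $t_0=t/\sqrt{\log N}$. We use the second part of Lemma~\ref{lem:meet} in range (II), where $\lambda_1t\ge\frac13\log N$, and the first part in range (III). For every block $B$ of the inner shuffle, this gives
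\begin{equation}\label{eq:innermeet}
\frac1{n|B|}\sum_{x\in B,\,y\in I}\mathsf s_{t_0}(x,y)\le C\exp\big(-\tfrac13\sqrt{\log N}\big).
\end{equation}

Let $\mathcal T$ be the time interval which starts at $t_0$ and has length $\min(t-2t_0,\log N)$. Let $\mathcal A'$ be the event that both end blocks ring during $\mathcal T$. Then $\P(\mathcal A')\to p$. On $\mathcal A'$, call the first ring of each end block in $\mathcal T$ \textbf{special}. We define $\tilde\nu^\omega$ by keeping the two special rings and intersecting the blocks of all other rings with $I$.

\emph{Step 1: the special rings.} Replace the special shuffle of $[1,k]$ by a shuffle of $[r+1,k]$, followed by swaps of the positions $1,\dots,r$ with independent uniform positions $z_1,\dots,z_r\in[r+1,k]$. Given that the $z_i$ are distinct, the resulting permutation is uniform on a set of $(k-r)!^2/(k-2r)!=(1-O(r^2/k))k!$ elements. So the replacement costs $O(r^2/k)=o(1)$ in total variation. Do the same at the other end, with positions $z_{r+1},\dots,z_{2r}$.

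Let $c_i\in I$ be the card of the inner shuffle which is at $z_i$ just after the corresponding special ring, and let $\mathbf c=(c_1,\dots,c_{2r})$. If the $c_i$ are distinct, the final deck is obtained from $\sigma'$, extended by the identity outside $I$, by exchanging each $c_i$ with the $i$-th card outside $I$. We denote this deck by $\Phi(\sigma',\mathbf c)$.

\emph{Step 2: $\mathbf c$ is nearly uniform and independent of $\sigma'$.} Let $\mathbf c'$ be uniform on $I^{2r}$ and independent of everything else. Let $\mathcal G$ be the event that the $4r$ cards $c_i,c_i'$ are distinct, and that for each $i$ the cards $c_i$ and $c_i'$ meet in the inner shuffle both before the corresponding special ring and between that ring and time $t$.

Given the inner shuffle, the $4r$ cards are independent, and each is uniform on a set of size at least $k-r$. So they are distinct with probability $1-O(r^2/k)$. To bound the probability of a missing meeting, we sum over all rings of end blocks in $\mathcal T$. Their expected number is at most $2\log N$. Seen from such a ring, the other rings are still Poisson, by the Mecke formula. So the inner shuffle, read forwards or backwards from there for time $t_0$, is an $(n,k,r)$-shuffle. Both just before and just after a ring of $B$, a uniform card of $B$ and a uniform card of $I$ occupy a uniform point of $B\times I$, independently of the shuffle. By \eqref{eq:innermeet},
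\[
\P(\mathcal A'\setminus\mathcal G)\le Cr^2/k+Cr\log N\exp\big(-\tfrac13\sqrt{\log N}\big)\to0 .
\]

Fix $\omega\in\mathcal A'$. All values of the inner trajectories, the $z_i$ and $\mathbf c'$ are then equally likely. On $\mathcal G$, exchange for each $i$ the trajectories of $c_i$ and $c'_i$ between their first and their last meeting, keep $z_i$, and replace $c_i'$ by $c_i$. This produces valid trajectories with the same meeting times for each pair $\{c_i,c_i'\}$. It is an involution of $\mathcal G$ which fixes $\sigma'$ and interchanges $\mathbf c$ and $\mathbf c'$. Hence, given $\omega$, the laws of $(\sigma',\mathbf c)$ and $(\sigma',\mathbf c')$ are within $\P(\mathcal G^c\mid\omega)$ in total variation.

\emph{Step 3: conclusion.} By Steps 1 and 2 and \eqref{eq:inner}, it remains to consider $\Phi(\sigma',\mathbf c)$ when $\sigma'$ has law $\mu_{n,a}$ and $\mathbf c$ is an independent uniform tuple of distinct cards. The map $\Phi$ is injective, and its image has $n!^2/(n-2r)!=(1-O(r^2/N))N!$ elements. Compare the first sum in \eqref{eq:W} for $\Phi(\sigma',\mathbf c)\in\mathcal S_N$ and for $\sigma'\in\mathcal S_n$. Including the prefactor, $4r$ terms change by $O(N^{-1/2})$, and the others by $O(rN^{-3/2})$. So the two values of $W$ differ by $O(r/\sqrt N)$. By \eqref{eq:tilt}, the law of $\Phi(\sigma',\mathbf c)$ has density $1+o(1)$ with respect to $\mu_{N,a}$, uniformly on its support.
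\end{proof}

\subsection{Proof of Theorem \ref{thm:main} in ranges (II) and (III)}
The density of $\nu_t$ is increasing, so $d(t)=\nu_t(E)-\mu_N(E)$ for an increasing set $E$. By Lemma~\ref{lem:censor} and Proposition~\ref{prop:glue}, $\nu_t(E)\le1-p+p\,\mu_{N,a}(E)+o(1)$. Using \eqref{eq:tilt}, we get
\[
d(t)\le1-p+\mu_N\big((pg_a-1)_+\big)+o(1)=\mu_N\big((1-pg_a)_+\big)+o(1)=\Theta(p,a)+o(1).
\]

If $a=0$, this matches \eqref{eq:ends}. If $a>0$, we are in range (II). Add independent boundary clocks to obtain the $(N,k,r^*)$-shuffle, and let $\omega^+$ denote the enlarged collection of rings. Then $\nu_t^{\omega^+}\preceq\nu_t^\omega$ by Lemma~\ref{lem:censor}, and $\E\TV{\nu_t^{\omega^+}-\mu_{N,a}}\to0$ by Corollary~\ref{cor:tilt}. The set $E=\{pg_a>1\}$ is increasing, because $W$ is. Splitting according to $\mathcal A$, we obtain
\[
d(t)\ge\nu_t(E\cup\mathcal F)-\mu_N(E\cup\mathcal F)\ge1-p+p\,\mu_{N,a}(E)-\mu_N(E)-o(1)=\Theta(p,a)-o(1).
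\]
This completes the proof. \qed

\medskip
For the shuffle with boundaries and very long blocks, we have proved cutoff but have not determined the profile. Lemma~\ref{lem:lln} suggests that the fluctuations of $\log Z_{0,t}$, which are caused by the clocks, become relevant there.

\begin{question}
What are the cutoff window and the limit profile of the $S_k$ shuffle with boundaries when $k$ is at least of order $N/\log N$?
\end{question}

\end{document}
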